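\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}

\title{A short elementary proof of the Guth--Katz\\ point--line incidence bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $m$ points and $n$ lines in $\R^3$ or $\C^3$, with at most $s$ lines in any
plane, determine at most
\[
7m^{1/2}n^{3/4}+4m^{2/3}n^{1/3}s^{1/3}+3m+4n
\]
incidences. The proof consists of two short lemmas and a count, and uses only undergraduate
algebra and calculus. It needs no polynomial partitioning, no B\'ezout theorem, no theory of
flat or ruled surfaces, and no induction on the configuration. It does not assume the
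Szemer\'edi--Trotter theorem, which follows in a few lines from the first lemma.
\end{abstract}

\section{Introduction}

Throughout, $\F$ is $\R$ or $\C$. For finite sets $P$ of points and $L$ of lines in $\F^d$,
let $I(P,L)$ be the number of pairs $(p,\ell)\in P\times L$ with $p\in\ell$.

\begin{theorem}\label{thm:main}
Let $P$ be a set of $m$ points and $L$ a set of $n$ lines in $\F^3$, such that no plane
contains more than $s$ lines of $L$. Then
\[
I(P,L)\le 7m^{1/2}n^{3/4}+4m^{2/3}n^{1/3}s^{1/3}+3m+4n .
\]
\end{theorem}

\paragraph{Previous proofs.}
Over $\R$, with an unspecified absolute constant, this bound is due to Guth and
Katz~\cite[Theorem~4.5]{GK}, who state it in terms of rich points. Their argument, of which
\cite{GuthBook} gives a textbook account, is the simplest earlier proof of the full bound that we know.
It takes as inputs the Szemer\'edi--Trotter theorem~\cite{ST} and polynomial partitioning,
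which rests on the Borsuk--Ulam theorem. It then studies the critical and flat lines of the
partitioning surface, bounds their number by a B\'ezout-type theorem, and handles them by
induction. (Ruled surfaces are needed in~\cite{GK} only for points on exactly two lines.)

Guth~\cite{GuthLow} gave a shorter proof of a weaker result, with an $\varepsilon$ loss in the
exponent and a hypothesis on all surfaces of low degree. Sharir and Solomon~\cite{SS} proved,
over $\R$ and under the hypothesis of Theorem~\ref{thm:main}, that
\begin{equation}\label{eq:SS}
I(P,L)\le A_{m,n}\bigl(m^{1/2}n^{3/4}+m\bigr)+B\bigl(m^{2/3}n^{1/3}s^{1/3}+n\bigr),
\end{equation}
where $B$ is absolute but $A_{m,n}$ grows without bound as $\log m/\log n\to 3/2$.
They use the Szemer\'edi--Trotter theorem, two polynomial partitions, B\'ezout's theorem, two
inductions over ranges of $m$, and, for $m>n^{3/2}$, facts about ruled surfaces.

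The Szemer\'edi--Trotter theorem was extended to $\C^2$ by T\'oth~\cite{Toth} and
Zahl~\cite{Zahl}. Recently Lewko~\cite{Lewko} found an algebraic proof that applies to all
fields and gives $3(mn)^{2/3}+m+n$ in characteristic zero; see also the independent work of
Miao and Xie~\cite{MX}. Building on this, Pham, Shen, Tran and Xue~\cite{PSTX} proved, without
partitioning, the three-dimensional bound $O\bigl(m^{1/2}(n^{3/2}+ns)^{1/2}+m+n\bigr)$ in zero
or large characteristic. It has the order of Theorem~\ref{thm:main} when $s=O(\sqrt n)$.
Their proof uses Lewko's theorem, the joints theorem, Koll\'ar's results on lines in surfaces,
intersection theory and induction.

\paragraph{What is new.}
Our contribution is the proof. It gives \eqref{eq:SS} with $A_{m,n}=7$ and $B=4$, treats all
$m,n,s$ and both fields at once, and quotes no result from incidence geometry, algebraic
geometry or topology. We delete lines with few points and points on few lines, and show that
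what remains lies in a few planes. This takes two lemmas.

\begin{itemize}
\item Lemma~\ref{lem:rank} puts the remaining lines on a surface of low degree. It replaces
polynomial partitioning by a choice of weights and the Cauchy--Schwarz inequality.
\item Lemma~\ref{lem:planes} shows that such a surface of least degree is a union of planes. It
replaces all the surface theory, and the induction, by two Taylor coefficients along one line.
\end{itemize}

The two simplifications are independent. A reader who grants polynomial partitioning and the
Szemer\'edi--Trotter theorem, as \cite{SS} does, can skip Section~\ref{sec:rank} altogether;
see Section~\ref{sec:remark}.

\paragraph{Sources of the ideas.}
Dvir and Gopi~\cite{DG} had the idea of obtaining a vanishing polynomial from the linear
dependencies along rich lines. They used rank bounds for design matrices, which are proved by
scaling~\cite{BDWY,DSW}; see also~\cite{DGOS}. For $m$ points in dimension $d$ and lines with
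about $r$ points, they need on the order of $m/r^{d-1}$ lines through each point.
Lemma~\ref{lem:rank} needs only $m/r^d$, and this factor of $r$ is what makes sharp bounds
possible. Choosing weights by optimizing a determinant is in the spirit of
Barthe~\cite{Barthe} and Forster~\cite{Forster}.

In Lemma~\ref{lem:planes}, differentiating a polynomial of least degree is the device of
\cite{KSS,Quil} for the joints problem. That three concurrent lines impose a second-order
condition on a surface is the idea behind the flat points of~\cite{GKjoints,EKS}. Following the
tangent plane along a line is classical; see, for example,~\cite{Segre}. The deletion process
and the final summation over planes are standard, and the latter appears in~\cite{SS}.

\paragraph{Conventions.}
``Vanishes on'' means ``vanishes identically on''. We use two basic facts. A polynomial of
degree less than $r$ with $r$ zeros on a line vanishes on that line. A polynomial that vanishes
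on a hyperplane is divisible by the equation of the hyperplane; consequently, a polynomial of
degree less than $r$ that vanishes on $r$ lines of a plane vanishes on that plane.

\section{Finding a surface of low degree}\label{sec:rank}

The idea is as follows. On a line with more than $2r$ points, a polynomial $f$ of degree less
than $r$ has fewer than half as many degrees of freedom as there are points. So, with suitable
weights, a point should carry at most half of the mass of $|f|^2$ on the line. A point on $k$
lines then carries at most $1/(k+1)$ of the total mass, and a space of functions that cannot
concentrate has small dimension.

\begin{lemma}\label{lem:rank}
Let $r\ge1$ be an integer, and let $P$ and $L$ be finite nonempty sets of points and lines
in $\F^d$. Suppose that each line of $L$ contains more than $2r$ points of $P$, and that each
$p\in P$ lies on $k_p\ge1$ lines of $L$. Let $V$ be the space of functions $P\to\F$ that are
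restrictions of polynomials of degree less than $r$. Then
\[
\dim V\le\sum_{p\in P}\frac1{k_p+1}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: choose weights.}
Fix an affine coordinate $t$ on each $\ell\in L$. For $p\in P\cap\ell$, let
$v_{p,\ell}\in\F^r$ be the column vector $(1,t(p),\dots,t(p)^{r-1})$. For weights
$w\in(0,1]^P$ put
\[
G_\ell=\sum_{p\in P\cap\ell}w_p\,v_{p,\ell}v_{p,\ell}^*,
\qquad
\Phi(w)=\prod_{\ell\in L}\frac{\det G_\ell}{\prod_{p\in P\cap\ell}w_p^{1/2}},
\]
where $*$ is the conjugate transpose. Any $r$ of the vectors on $\ell$ form an invertible
Vandermonde matrix, so $G_\ell$ is positive definite.

We claim that $\Phi$ attains a minimum. List the weights on $\ell$ as $w_1\ge\dots\ge w_j$.
Keeping only the $r$ summands of $G_\ell$ with the largest weights gives
$\det G_\ell\ge\delta\,w_1\cdots w_r$, where $\delta>0$ is the least squared modulus of
the finitely many Vandermonde determinants. Since $j>2r$ and all weights are at most $1$, we
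also have $w_1\cdots w_j\le(w_1\cdots w_r)^2w_j$. So the factor of $\Phi$ belonging to $\ell$
is at least $\delta w_j^{-1/2}$. Every point is on a line, and hence
$\Phi(w)\ge\delta^{|L|}(\min_p w_p)^{-1/2}$. Thus $\Phi\to\infty$ as $\min_pw_p\to0$, and the
claim follows by compactness.

Fix a minimizer $w$. By the formula for the derivative of a determinant,
\[
\lambda_{p,\ell}:=w_p\frac{\partial}{\partial w_p}\log\det G_\ell
=w_p\,v_{p,\ell}^*G_\ell^{-1}v_{p,\ell}>0\qquad(p\in P\cap\ell).
\]
We are free to decrease $w_p$, so $\partial\log\Phi/\partial w_p\le0$. This says that
$\sum_{\ell\ni p}\lambda_{p,\ell}\le k_p/2$. By the inequality between the arithmetic and
harmonic means,
\begin{equation}\label{eq:balance}
\sum_{\ell\ni p}\frac1{\lambda_{p,\ell}}\ge 2k_p\qquad\text{for every }p\in P.
\end{equation}

\emph{Step 2: no function in $V$ concentrates at a point.}
Give $V$ the inner product with norm $\|f\|^2=\sum_{q\in P}w_q|f(q)|^2$. Let $f\in V$, let
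$p\in P$, and let $\ell\in L$ pass through $p$. On $\ell$, the function $f$ is a polynomial in
$t$ of degree less than $r$. So there is $a\in\F^r$ with $f(q)=a^*v_{q,\ell}$ for all
$q\in P\cap\ell$. The Cauchy--Schwarz inequality
$|a^*v|^2\le(a^*G_\ell a)(v^*G_\ell^{-1}v)$, with $v=v_{p,\ell}$, gives
\[
\frac{w_p|f(p)|^2}{\lambda_{p,\ell}}\le a^*G_\ell a=\sum_{q\in P\cap\ell}w_q|f(q)|^2 .
\]
Sum over the $k_p$ lines through $p$. On the right, $p$ occurs $k_p$ times and every other
point occurs at most once. By \eqref{eq:balance} we get
$2k_pw_p|f(p)|^2\le(k_p-1)w_p|f(p)|^2+\|f\|^2$, that is,
\begin{equation}\label{eq:spread}
w_p|f(p)|^2\le\frac{\|f\|^2}{k_p+1}.
\end{equation}

\emph{Step 3: sum over the points.}
Let $f_1,\dots,f_N$ be an orthonormal basis of $V$, and put $S_p=\sum_i|f_i(p)|^2$. The
function $f=\sum_i\overline{f_i(p)}f_i$ has $f(p)=\|f\|^2=S_p$, so \eqref{eq:spread} gives
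$w_pS_p\le1/(k_p+1)$. Therefore
\[
N=\sum_i\|f_i\|^2=\sum_{p\in P}w_pS_p\le\sum_{p\in P}\frac1{k_p+1}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:prune}
Let $P$ be a set of $m\ge1$ points and $L$ a set of $n$ lines in $\F^d$. Let $r\ge1$ be an
integer and let $k\ge d!\,m/r^d$ be real. Then there are $P'\subseteq P$ and $L'\subseteq L$,
possibly empty, such that:
\begin{enumerate}
\item[(a)] $I(P,L)\le I(P',L')+2rn+km$;
\item[(b)] each line of $L'$ contains more than $2r$ points of $P'$, and each point of $P'$
lies on more than $k$ lines of $L'$;
\item[(c)] some nonzero polynomial of degree less than $r$ vanishes on all lines of $L'$.
\end{enumerate}
\end{corollary}

\begin{proof}
As long as possible, delete a line containing at most $2r$ of the remaining points, or a point
lying on at most $k$ of the remaining lines. What is left satisfies (a) and (b). If $L'$ is
empty, the polynomial $1$ satisfies (c). Otherwise Lemma~\ref{lem:rank}, applied to $P'$ and
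$L'$, gives
\[
\dim V<\frac mk\le\frac{r^d}{d!}\le\binom{r+d-1}{d}.
\]
The last number is the dimension of the space of polynomials of degree less than $r$. So some
nonzero polynomial of degree less than $r$ is zero on $P'$. By (b), it vanishes on each line
of $L'$.
\end{proof}

\section{Triple points force planes}\label{sec:planes}

A \emph{triple point} of a set of lines is a point that lies on at least three of them.

\begin{lemma}\label{lem:planes}
Let $L$ be a finite set of lines in $\F^3$, each containing more than $2r$ triple points
of $L$. If some nonzero polynomial of degree less than $r$ vanishes on all lines of $L$, then
there is a family of fewer than $r$ planes such that each line of $L$ lies in one of them.
\end{lemma}

\begin{proof}
Let $f$ be such a polynomial of least degree. Write $f=hg$, where $h$ is a (possibly empty)
product of polynomials of degree one and $g$ has no factor of degree one. If $g$ is constant,
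the factors of $h$ give the required planes. Suppose that $g$ is not constant, so that some
first partial derivative $\partial g$ is nonzero.

The nonzero polynomial $h\,\partial g$ has smaller degree than $f$, so it fails to vanish on
some $\ell\in L$. Then $h$ does not vanish on $\ell$, so $g$ does. Hence
$\partial f=h\,\partial g$ along $\ell$, and so $\nabla f$ does not vanish on $\ell$.

Choose affine coordinates in which $\ell$ is the $z$-axis, and expand $f$ in powers of $x$
and $y$:
\[
f=xA(z)+yB(z)+Q(x,y,z)+(\text{terms of degree at least $3$ in }x,y),
\]
where $Q$ is homogeneous of degree two in $x,y$. The polynomials $A$ and $B$ have degree less
than $r$. They are not both zero, because $\nabla f=(A,B,0)$ along $\ell$; say $A\ne0$.

Any other line of $L$ through a point $(0,0,c)$ of $\ell$ has the form
$t\mapsto(\alpha t,\beta t,c+\gamma t)$ with $(\alpha,\beta)\ne(0,0)$. Substitute this into $f$.
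The coefficients of $t$ and $t^2$ must be zero:
\begin{align}
\alpha A(c)+\beta B(c)&=0,\label{eq:first}\\
\gamma\bigl(\alpha A'(c)+\beta B'(c)\bigr)+Q(\alpha,\beta,c)&=0.\label{eq:second}
\end{align}
Let $W=AB'-A'B$, and suppose that $W(c)\ne0$. Then \eqref{eq:first} determines $(\alpha,\beta)$
up to a scalar, which we fix by rescaling $t$. Also $\alpha A'(c)+\beta B'(c)\ne0$, since
otherwise $(\alpha,\beta)$ would be in the kernel of a matrix with determinant $W(c)$. So
\eqref{eq:second} determines $\gamma$. Thus at most one other line of $L$ passes through
$(0,0,c)$, and this point is not a triple point.

It follows that $W$ has more than $2r$ roots. Its degree is less than $2r$, so $W=0$. Hence
$(B/A)'=0$, that is, $B=\kappa A$ for a constant $\kappa$.

More than $r$ of the triple points $(0,0,c)$ have $A(c)\ne0$. Choose a line of
$L\setminus\{\ell\}$ through each of them. These lines are distinct, and by \eqref{eq:first}
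they satisfy $\alpha+\kappa\beta=0$, so they all lie in the plane $\pi=\{x+\kappa y=0\}$.
Therefore $f$ vanishes on $\pi$. But $h$ does not vanish on $\pi$, because $\ell\subset\pi$.
So $g$ vanishes on $\pi$ and is divisible by $x+\kappa y$, a contradiction.
\end{proof}

\section{Counting incidences}\label{sec:count}

We may assume that $m,n\ge1$, since otherwise there are no incidences.

\begin{corollary}[Szemer\'edi--Trotter]\label{cor:ST}
Any $m$ points and $n$ lines in $\F^2$ determine at most $4m^{2/3}n^{2/3}+m+2n$ incidences.
\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor:prune} with $d=2$, $r=\lceil m^{2/3}n^{-1/3}\rceil$ and $k=1+2m/r^2$.
By (c), $|L'|<r$. By (b), any line of $L'$ would meet more than $2r$ other lines of $L'$. So
$L'$ is empty, and (a) bounds the number of incidences by
$2rn+m+2m^2/r^2\le4m^{2/3}n^{2/3}+m+2n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
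Apply Corollary~\ref{cor:prune} with $d=3$, $r=\lceil2m^{1/2}n^{-1/4}\rceil$ and $k=2+6m/r^3$.
By (a),
\begin{equation}\label{eq:loss}
I(P,L)\le I(P',L')+2rn+2m+6m^2/r^3 .
\end{equation}
By (b), every point of $P'$ is a triple point of $L'$. So (b), (c) and Lemma~\ref{lem:planes}
give planes $\pi_1,\dots,\pi_j$, with $j\le r-1$, such that each line of $L'$, and hence each
point of $P'$, lies in one of them. Assign each of these points and lines to the first plane
that contains it. Say that $\pi_i$ receives $m_i$ points and $n_i\le s$ lines.

If $p\in\ell$ and the two are assigned to different planes, then the plane of $p$ comes first.
That plane does not contain $\ell$, so it meets $\ell$ only at $p$. There are therefore at most
$(r-1)n$ such incidences. By Corollary~\ref{cor:ST} and H\"older's inequality, the number of
all other incidences between $P'$ and $L'$ is at most
\[
\sum_i\bigl(4m_i^{2/3}n_i^{2/3}+m_i+2n_i\bigr)
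\le4s^{1/3}\sum_im_i^{2/3}n_i^{1/3}+m+2n
\le4m^{2/3}n^{1/3}s^{1/3}+m+2n .
\]
Together with \eqref{eq:loss}, this gives
\[
I(P,L)\le(3r+1)n+6m^2/r^3+4m^{2/3}n^{1/3}s^{1/3}+3m .
\]
By the choice of $r$, we have $(3r+1)n\le6m^{1/2}n^{3/4}+4n$ and
$6m^2/r^3\le\frac34m^{1/2}n^{3/4}$. The theorem follows.
\end{proof}

\section{A variant with the customary inputs}\label{sec:remark}

The proof is now complete. For a direct comparison with \cite{GK,SS}, we note how little is
needed over $\R$ if one grants the Szemer\'edi--Trotter theorem and the polynomial partitioning
theorem~\cite[Theorem~4.1]{GK}. The latter gives, for each integer $r\ge1$, a nonzero
polynomial $f$ of degree less than $r$ such that each connected component, or cell, of
$\{f\ne0\}$ contains $O(m/r^3)$ points of $P$. Take $r=\lceil2m^{1/2}n^{-1/4}\rceil$ as before.

A line on which $f$ does not vanish contains fewer than $r$ zeros of $f$, and these cut it into
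at most $r$ intervals. So all but at most $2r$ of its points of $P$ are followed along the line
by a point of $P$ in the same cell. There are $O(m^2/r^3)$ pairs of points in a common cell,
and each pair determines one line. Such lines therefore contribute $O(rn+m^2/r^3)$ incidences.

To the other lines, apply the deletion process of Corollary~\ref{cor:prune} with $k=2$.
Properties (a) and (b) hold as before, and $f$ itself gives (c). This proves \eqref{eq:loss} up
to constant factors in the error terms, without Lemma~\ref{lem:rank}. The rest of the proof of
Theorem~\ref{thm:main} is unchanged, apart from the constants. So, given these two inputs,
Lemma~\ref{lem:planes} is the only lemma required.

\end{document}
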